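\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools,a4wide,hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[prop]{Remark}

\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Gl}{Gl}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Spc}{Spc}
\newcommand{\id}{\mathrm{id}}
\newcommand{\inc}{\mathrm{in}}
\newcommand{\Sp}{\mathrm{Sp}^{\omega}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\C}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\K}{\mathcal K}
\newcommand{\R}{\mathcal R}
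\newcommand{\T}{\mathcal T}
\newcommand{\V}{\mathcal V}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}

\title{Smooth and proper categories of every chromatic type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every prime $p$ and every $n \ge 1$ we construct a smooth $\mathbb E_1$-ring whose underlying spectrum is a finite $p$-power torsion spectrum of type $n$.
In particular, a non-zero dualisable stable $\infty$-category can vanish rationally.

More generally, we classify the supports of smooth and proper categories over an arbitrary rigid symmetric monoidal stable $\infty$-category: they are exactly the supports of its objects.
Each support is realised by the orthogonal to six exceptional objects in a category with a full exceptional collection of length six.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

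\section*{Introduction}

Let $\V$ be a \emph{rigid category}, i.e.\ a small idempotent complete stable $\infty$-category with a symmetric monoidal structure that is exact in each variable and for which every object is dualisable.
The main example for us is the category $\Sp$ of finite spectra.
A $\V$-linear category $\D$ is \emph{proper} if its morphism objects $\hom(a, b)$ lie in $\V$, and \emph{smooth} if its diagonal bimodule is perfect.
Together these conditions say that $\D$ is dualisable among small $\V$-linear categories, see Blumberg--Gepner--Tabuada~\cite{BGT} and Hoyois--Scherotzke--Sibilla~\cite{HSS}.

For proper $\D$ let $I(\D) \subset \V$ be the thick tensor ideal generated by all the morphism objects.
The base change of $\D$ along a symmetric monoidal exact functor $F\colon \V \to \V'$ is zero precisely when $F$ kills $I(\D)$.
The subset of the Balmer spectrum $\Spc \V$ corresponding to $I(\D)$ is the \emph{support} of $\D$.

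\medskip
\begin{center}
\emph{We determine all supports of smooth and proper categories.}
\end{center}
\medskip

Algebraic geometry suggests that such a support should be open and closed, like the image of a smooth proper morphism of schemes.
In this spirit Belmans--Okawa--Ricolfi~\cite{BOR} conjectured that, for a smooth proper family, the non-trivial semiorthogonal decompositions form an open and closed part of the moduli space of all of them.
Over the sphere spectrum the corresponding question is whether a smooth and proper category that vanishes rationally has to be zero, and if not, which chromatic types can occur.
We have not seen this form of the question posed in print, and we know of no earlier example of positive type.

\subsection*{Chromatic type}
Fix a prime $p$.
A finite spectrum has \emph{type $n$} if $K(n)$ is the first Morava $K$-theory at $p$ that does not vanish on it.
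All types occur by Mitchell~\cite{Mi}, and by Hopkins--Smith~\cite{HS} the type determines the thick subcategory generated by a finite $p$-local spectrum.
Our first theorem says that smoothness puts no restriction on it.

\begin{theorem} \label{t: sphere}
For every finite spectrum $V$ there is an $\mathbb E_1$-ring $A$ such that
\begin{enumerate}
	\item the underlying spectrum of $A$ is finite and generates the same thick subcategory of $\Sp$ as $V$;
	\item $A$ is a perfect module over $A \otimes A^{\mathrm{op}}$.
\end{enumerate}
In particular, for every prime $p$ and every $n \ge 1$ there is a smooth and proper stable $\infty$-category $\Perf A$ with $A$ a $p$-power torsion spectrum of type exactly $n$.
\end{theorem}

The two obvious candidates each have only one of the required finiteness properties.
The ring $\End V$ is finite, but for $V$ of positive type it is not smooth: its diagonal corresponds to the colocalisation of the sphere at $V$, which is not compact.
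The $\mathbb E_1$-ring obtained from the sphere by freely killing $p$ is smooth, but it is not finite.
Theorem~\ref{t: sphere} should also be contrasted with the theorem of Antieau--Gepner~\cite{AG} that every Azumaya algebra over the sphere is Morita trivial.

\subsection*{Arbitrary rigid base}
Write $\langle V \rangle$ for the thick tensor ideal generated by $V \in \V$.
An object $E$ of a proper $\V$-linear category is \emph{exceptional} if $\one \to \hom(E, E)$ is an equivalence.
Theorem~\ref{t: sphere} is the case $\V = \Sp$ of the following.

\begin{theorem} \label{t: supports}
Let $\V$ be a rigid category.
\begin{enumerate}
	\item For every $V \in \V$ there are a smooth and proper $\V$-linear category $\T$ with a full exceptional collection of length six, and a second exceptional collection of length six in $\T$, whose right orthogonal $\R$ is smooth and proper and satisfies $I(\R) = \langle V \rangle$.
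	\item Every additive invariant vanishes on $\R$.
	\item A subset of $\Spc \V$ is the support of a smooth and proper $\V$-linear category if and only if it is closed and has quasi-compact complement.
\end{enumerate}
\end{theorem}

No Noetherian or connectivity assumption is made, so the theorem applies equally to finite $G$-spectra and to dualisable motivic spectra.

For $\V = \Perf k$ with $k$ an ordinary commutative ring, the sets in (3) are zero loci of finitely many functions.
This case is included, but it is not our subject.
The difficulty over a general base is that supports need not be zero loci.
Over the sphere, for example, all elements of positive degree are nilpotent by Nishida~\cite{Ni}, so for $n \ge 2$ the support of a type $n$ spectrum is not cut out by maps between invertible objects.
We get around this in two steps.
First we exhibit the support of $V$ as the degeneracy locus of a single natural transformation $L \to \id$, where $L$ is an autoequivalence of an auxiliary category.
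Then we give a construction that accepts such a non-commutative equation as its input.

\subsection*{Phantom of an adjunction}
The construction just mentioned uses no tensor product.
Call an exact endofunctor $P$ of a stable $\infty$-category \emph{split} if it has a right adjoint $Q$ and there is an equivalence of functors
$$
	QP \simeq P \oplus Q.
$$
The equivalence is not required to be compatible with anything.

\begin{theorem} \label{t: adjunction}
Let $\C$ be a $\V$-linear category and $P$ a split $\V$-linear endofunctor of $\C$.
Then there is a $\V$-linear category $\T$ with two semiorthogonal decompositions
$$
	\T = \langle \C, \C, \C \rangle = \langle \R, \C, \C, \C \rangle
$$
such that
\begin{enumerate}
	\item $\R = 0$ if and only if $P = 0$;
	\item if $\C$ is smooth and proper and $P$ has a left adjoint, then $\T$ and $\R$ are smooth and proper.
\end{enumerate}
\end{theorem}

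Non-zero smooth and proper categories with vanishing additive invariants are known as phantoms.
The first ones over a field were found by Gorchinskiy--Orlov~\cite{GO} and B\"ohning--Graf von Bothmer--Katzarkov--Sosna~\cite{BBKS}.
The closest relative of Theorem~\ref{t: adjunction} is the example of Krah~\cite{Kr}, a non-full exceptional collection of maximal length on a rational surface.
He obtains its classes from those of a full collection by an involution of the Euler lattice.
Our second decomposition has the same numerical origin, see Remark~\ref{r: numerical}.

\subsection*{Structure of the paper}
\S\ref{s: linear} collects the facts on linear categories and gluing that we use.

Theorem~\ref{t: adjunction} is proved in \S\ref{s: adjunction}.

\S\ref{s: cones} supplies split functors.
By Proposition~\ref{p: split}, for any autoequivalence $L$ and any $\eta\colon L \to \id$ the cofibre of the fourth power of $\eta$ is split.

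In \S\ref{s: Kronecker} we attach such a pair $(L, \eta)$ to an object $V \in \V$ and deduce Theorems~\ref{t: sphere} and~\ref{t: supports}.

\subsection*{Conventions}
Categories are small, stable and idempotent complete, and functors are exact.
Functors and natural transformations between $\V$-linear categories are $\V$-linear.
We write $\map(a, b)$ for the mapping spectrum and $[a, b]$ for the graded group $\pi_* \map(a, b)$.

Composition of functors is denoted by juxtaposition.
Whiskering on the right is left out of the notation when the source and target make it clear.
Equalities between morphisms, including natural transformations, are meant in the homotopy category.

In a semiorthogonal decomposition $\langle \A_1, \ldots, \A_r \rangle$ there are no morphisms from $\A_j$ to $\A_i$ for $j > i$.

\section{Linear categories} \label{s: linear}
Fix a rigid category $\V$.
In \S\ref{ss: smooth} we spell out smoothness and base change, and in \S\ref{ss: gluing} we discuss gluing.
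The material is standard, see \cite{HSS} for the general framework.

\subsection{Smoothness and base change} \label{ss: smooth}
A \emph{$\V$-linear category} is a $\V$-module in categories.
For objects $a, b$ of such a category, $\hom(a, b) \in \mathrm{Ind}\, \V$ represents the functor $v \mapsto \map(v \otimes a, b)$.

Since $\V$ is rigid, adjoints of $\V$-linear functors are $\V$-linear.
The class of functors having a left (resp.\ right) adjoint is closed under composition, fibres and cofibres.
Indeed, finite limits and colimits of corepresentable (resp.\ representable) spectrum-valued functors are again of this kind.

Let $\D$ be proper.
Call an endofunctor of $\D$ \emph{elementary} if it has the form $\hom(a, -) \otimes b$.
These functors correspond to the representable bimodules.
Thus $\D$ is smooth if and only if $\id_\D$ lies in the thick subcategory of $\Fun_\V(\D, \D)$ generated by the elementary functors.

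\begin{lemma} \label{l: smooth}
Let $\D$ be smooth and proper.
\begin{enumerate}
	\item There is $G \in \D$ such that the objects $v \otimes G$, $v \in \V$, generate $\D$ as a thick subcategory. For such $G$ we have $I(\D) = \langle \hom(G, G) \rangle$.
	\item If the inclusion $i\colon \R \to \D$ of a full $\V$-linear subcategory has a left adjoint $\pi$, then $\R$ is smooth and proper.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The identity is built from finitely many functors $\hom(a_j, -) \otimes b_j$.
Evaluating on an object shows that $G = \bigoplus_j b_j$ generates.
The formula for $I(\D)$ follows from $\hom(v \otimes G, w \otimes G) = v^\vee \otimes w \otimes \hom(G, G)$.

(2) Properness is inherited.
The operation $\Phi \mapsto \pi \Phi i$ is exact, takes $\id_\D$ to $\id_\R$, and takes $\hom(a, -) \otimes b$ to $\hom(\pi a, -) \otimes \pi b$.
\end{proof}

Let $F\colon \V \to \V'$ be a symmetric monoidal functor of rigid categories.
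The base change $\D \otimes_\V \V'$ is generated over $\V'$ by the images of the objects of $\D$, and the morphism object between the images of $a$ and $b$ is $F \hom(a, b)$.
Hence for proper $\D$
\begin{equation} \label{eq: vanishing}
	\D \otimes_\V \V' = 0 \iff I(\D) \subset \ker F.
\end{equation}
Base change acts on functors and natural transformations, and it preserves composition and cofibre sequences.
It therefore preserves adjunctions and semiorthogonal decompositions.

Every thick tensor ideal $J \subset \V$ is the kernel of such an $F$.
One takes for $\V'$ the idempotent completion of the Verdier quotient $\V/J$, see \cite[Theorem I.3.6]{NS}.

\subsection{Gluing} \label{ss: gluing}
For a functor $\Phi\colon \B \to \A$ let $\Gl(\Phi)$ be the comma category of triples $(a, b, f)$ with $a \in \A$, $b \in \B$ and $f\colon a \to \Phi b$.
We have
\begin{equation} \label{eq: comma}
	\map\big((a, b, f), (a', b', f')\big) = \fib\big(\map(a, a') \oplus \map(b, b') \to \map(a, \Phi b')\big),
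\end{equation}
where the arrow is $(\ph, \ph') \mapsto f' \circ \ph - \Phi\ph' \circ f$.
The same formula holds for $\hom$.
The natural cofibre sequence
\begin{equation} \label{eq: filtration}
	(0, b, 0) \to (a, b, f) \to (a, 0, 0)
\end{equation}
gives a semiorthogonal decomposition $\Gl(\Phi) = \langle \A, \B \rangle$.
Gluing commutes with base change, because the comparison functor is fully faithful by \eqref{eq: comma} and its image generates by \eqref{eq: filtration}.

For dg-categories the next lemma is well known, see Kuznetsov--Lunts~\cite{KL}.

\begin{lemma} \label{l: gluing}
Suppose that $\A$ and $\B$ are smooth and proper and that $\Phi$ has a left adjoint $\Phi^L$.
Then $\Gl(\Phi)$ is smooth and proper, and its projections to $\A$ and $\B$ have left adjoints.
\end{lemma}
\begin{proof}
Properness follows from \eqref{eq: comma}.
The same formula shows that the left adjoints of the projections are $a \mapsto (a, \Phi^L a, \text{unit})$ and $b \mapsto (0, b, 0)$.

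By \eqref{eq: filtration} the identity of $\Gl(\Phi)$ is an extension of two functors $j \circ \id \circ e$, where $e$ is one of the projections and $j$ is the corresponding inclusion.
Replacing $\id$ here by $\hom(c, -) \otimes c'$ gives the elementary functor $\hom(e^L c, -) \otimes j c'$.
So smoothness of $\A$ and $\B$ implies that of $\Gl(\Phi)$.
\end{proof}

\section{Phantom of an adjunction} \label{s: adjunction}
This section contains the proof of Theorem~\ref{t: adjunction}.
The category $\T$ is defined in \S\ref{ss: T}, and three functors from $\C$ to $\T$ in \S\ref{ss: functors}.
We show that they form a semiorthogonal sequence in \S\ref{ss: semiorthogonality}, and decide when they generate in \S\ref{ss: remainder}.

Fix $\C$ and a split functor $P$.
Let $\iota\colon \id \to QP$ and $\eps\colon PQ \to \id$ be the unit and the counit.
Choose mutually inverse equivalences
$$
	\theta = (\theta_P, \theta_Q)\colon QP \to P \oplus Q, \qquad (\alpha, \beta)\colon P \oplus Q \to QP.
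$$

\subsection{The glued category} \label{ss: T}
Put $U = \id \oplus P \oplus Q$.
We label the summands by $1, P, Q$ and denote their inclusions by $\inc_1, \inc_P, \inc_Q$.
The components of a morphism $\psi$ with target $Uc$ are written $\psi_1, \psi_P, \psi_Q$.

The functor $UU$ is the sum of the nine composites $AB$ with $A, B \in \{\id, P, Q\}$.
Define $m\colon UU \to U$ by listing its components $(m_1, m_P, m_Q)$ on each of them:
\begin{equation} \label{eq: table}
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|ccc}
	& B = \id & B = P & B = Q \\ \hline
	A = \id & (\id, 0, 0) & (0, \id, 0) & 0 \\
	A = P & 0 & (0,\ \eps P \circ P\alpha,\ 0) & (\eps,\ \eps P \circ P\beta,\ Q\eps \circ \alpha Q) \\
	A = Q & (0, 0, \id) & (0, \theta_P, \theta_Q) & (0,\ 0,\ Q\eps \circ \beta Q)
\end{array}
\end{equation}

Let $\Psi\colon \Gl(U) \to \C$ be the functor
$$
	\Psi(M_2, M_3, g) = \fib(m \circ Ug\colon UM_2 \to UM_3),
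$$
and set $\T = \Gl(\Psi)$.
By \S\ref{ss: gluing} we have $\T = \langle \C, \C, \C \rangle$.
An object $M$ of $\T$ consists of objects $M_1, M_2, M_3 \in \C$, morphisms
$$
	f\colon M_1 \to UM_2, \qquad g\colon M_2 \to UM_3,
$$
and a null-homotopy of $m \circ Ug \circ f$.

For $M, N \in \T$ let $C(M, N)$ be the complex of graded abelian groups
$$
	\bigoplus_{i = 1}^3 [M_i, N_i] \xrightarrow{\ d^0\ } [M_1, UN_2] \oplus [M_2, UN_3] \xrightarrow{\ d^1\ } [M_1, UN_3],
$$
placed in degrees $0, 1, 2$, with
\begin{align*}
	d^0(\ph_1, \ph_2, \ph_3) &= (f^N \circ \ph_1 - U\ph_2 \circ f^M,\ g^N \circ \ph_2 - U\ph_3 \circ g^M), \\
	d^1(\psi, \chi) &= m \circ (Ug^N \circ \psi + U\chi \circ f^M).
\end{align*}
The null-homotopies do not enter this complex.

\begin{lemma} \label{l: spectral sequence}
If $H^1 C(M, N) = H^2 C(M, N) = 0$, then taking components is an isomorphism $[M, N] \to H^0 C(M, N)$.
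\end{lemma}
\begin{proof}
Apply \eqref{eq: comma} twice and expand the fibre defining $\Psi$.
This gives a filtration of $\map(M, N)$ with three graded pieces
$$
	\bigoplus_i \map(M_i, N_i), \qquad \Sigma^{-1}\big(\map(M_1, UN_2) \oplus \map(M_2, UN_3)\big), \qquad \Sigma^{-2}\map(M_1, UN_3).
$$
On homotopy groups the connecting maps are $d^0$ and $d^1$.
By assumption the second page of the resulting spectral sequence is concentrated in column $0$.
\end{proof}

\subsection{Three functors} \label{ss: functors}
To give a functor $\C \to \T$ it is enough to give three endofunctors of $\C$ and natural transformations $f, g$ with $m \circ Ug \circ f = 0$, and then to choose a null-homotopy.
In the following definitions any choice will do.

The functor $Y$ has components $(P, \id, \id)$, with
$$
	f = \inc_P, \qquad g = \inc_1.
$$
The composite $Ug \circ f$ factors through the summand $A = P$, $B = \id$, on which $m$ is zero.

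The functor $X$ has components $(\id, \id, P)$, with
$$
	f = \inc_1, \qquad g = \inc_Q \circ \iota.
$$
Now $Ug \circ f$ factors through the summand $A = \id$, $B = Q$, on which $m$ is again zero.

The functor $Z$ has components $(\id, P, Z_3)$, where $Z_3 = P \oplus PP$.
Denote the inclusions of the two summands of $Z_3$ by $j$ and $j'$, and put
$$
	f = \inc_Q \circ \iota, \qquad g_1 = j, \qquad g_Q = Qj' \circ \iota P.
$$
It remains to define $g_P\colon P \to PZ_3$.
By the last row of \eqref{eq: table},
$$
	m \circ Ug \circ f = (0, 0, s) + (0, \theta_P, \theta_Q) \circ Qg_P \circ \iota,
	\quad \text{where} \quad
	s = (Qg_1 + Q\eps \circ \beta Q \circ Qg_Q) \circ \iota.
$$
By adjunction there is a unique $g_P$ with $Qg_P \circ \iota = -\beta \circ s$.
Since $\theta \circ \beta = (0, \id)$, this choice makes $m \circ Ug \circ f$ vanish.

\subsection{Semiorthogonality} \label{ss: semiorthogonality}
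We first shorten the complexes that compute morphisms out of $Xc$ and $Zc$.
The following observation is used twice: a complex of abelian groups
$$
	0 \to D^0 \to D' \oplus D'' \to D^2 \to 0
$$
is exact as soon as its components $D^0 \to D'$ and $D'' \to D^2$ are bijective.

\begin{lemma} \label{l: small complexes}
Let $c \in \C$, and let $N \in \T$ have structure morphisms $f, g$.
\begin{enumerate}
	\item The projection from $C(Xc, N)$ onto
	\begin{equation} \label{eq: X}
		[c, N_1] \xrightarrow{(f_P,\, f_Q)} [c, PN_2 \oplus QN_2] \xrightarrow{\ m_Q \circ Ug\ } [c, QN_3]
	\end{equation}
	is a quasi-isomorphism.
	\item The projection from $C(Zc, N)$ onto
	\begin{equation} \label{eq: Z}
		[c, N_1] \xrightarrow{(f_1,\, f_P)} [c, N_2 \oplus PN_2] \xrightarrow{(g_1,\ \eps \circ Pg_Q)} [c, N_3]
	\end{equation}
	is a quasi-isomorphism.
\end{enumerate}
In both cases the projection keeps $\ph_1$ in degree $0$, the two indicated components of $\psi$ in degree $1$, and the indicated component in degree $2$.
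\end{lemma}
\begin{proof}
(1) The morphism $f^{Xc}$ lands in the summand $1$, and $m_Q$ vanishes on the first row of \eqref{eq: table}.
So the projection is a chain map.
Its kernel consists of the pairs $(\ph_2, \ph_3) \in [c, N_2] \oplus [Pc, N_3]$ in degree $0$, the pairs $(\psi_1, \chi)$ in degree $1$, and $[c, N_3 \oplus PN_3]$ in degree $2$.

The components $\psi_1$ and $\chi_Q$ of $d^0(0, \ph_2, \ph_3)$ are
$$
	-\ph_2, \qquad g_Q \circ \ph_2 - Q\ph_3 \circ \iota.
$$
By adjunction, $(\ph_2, \ph_3) \mapsto (\psi_1, \chi_Q)$ is bijective.
On the remaining components $(\chi_1, \chi_P)$ the map $d^1$ is the identity, by the first row of \eqref{eq: table}.
Hence the kernel is exact.

(2) The morphism $f^{Zc}$ lands in the summand $Q$, and $m_1$ vanishes on the last row of \eqref{eq: table}.
So this projection is a chain map too.
Its kernel consists of the pairs $(\ph_2, \ph_3) \in [Pc, N_2] \oplus [Z_3c, N_3]$ in degree $0$, the pairs $(\psi_Q, \chi)$ in degree $1$, and $[c, PN_3 \oplus QN_3]$ in degree $2$.

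The components $\psi_Q$, $\chi_1$ and $\chi_Q$ of $d^0(0, \ph_2, \ph_3)$ are
$$
	-Q\ph_2 \circ \iota, \qquad g_1 \circ \ph_2 - \ph_3 \circ j, \qquad g_Q \circ \ph_2 - Q(\ph_3 \circ j') \circ \iota P.
$$
This is a triangular system in $\ph_2$, $\ph_3 \circ j$, $\ph_3 \circ j'$ with bijective diagonal terms.
On the remaining component $\chi_P$ the map $d^1$ is $\chi_P \mapsto \theta \circ Q\chi_P \circ \iota$, which is bijective.
Hence the kernel is exact.
\end{proof}

\begin{prop} \label{p: semiorthogonal}
The functors $Y$, $X$, $Z$ are fully faithful and have right adjoints.
For all $c, c' \in \C$,
$$
	[Xc, Yc'] = [Zc, Yc'] = [Zc, Xc'] = 0.
$$
\end{prop}
\begin{proof}
All components of $Y$, $X$, $Z$ have right adjoints.
So by \eqref{eq: comma} the functor $c \mapsto \map(Yc, N)$ is a finite limit of representable functors, hence representable.
The same holds for $X$ and $Z$.

For the other claims we use Lemmas~\ref{l: spectral sequence} and~\ref{l: small complexes}.
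Complexes \eqref{eq: X} and \eqref{eq: Z} are obtained by applying $[c, -]$ to the following sequences.
$$
\renewcommand{\arraystretch}{1.7}
\begin{array}{c|l}
	(Xc, Yc') & Pc' \xrightarrow{(\id,\, 0)} Pc' \oplus Qc' \xrightarrow{(0,\, \id)} Qc' \\
	(Zc, Yc') & Pc' \xrightarrow{(0,\, \id)} c' \oplus Pc' \xrightarrow{(\id,\, 0)} c' \\
	(Zc, Xc') & c' \xrightarrow{(\id,\, 0)} c' \oplus Pc' \xrightarrow{(0,\, \id)} Pc' \\
	(Xc, Xc') & c' \xrightarrow{\ 0\ } Pc' \oplus Qc' \xrightarrow{(\alpha,\, \beta)} QPc' \\
	(Zc, Zc') & c' \xrightarrow{\ 0\ } Pc' \oplus PPc' \xrightarrow{(j,\, j')} Z_3c'
\end{array}
$$
The third and fifth lines use the identity $\eps P \circ P\iota = \id$.
The fourth uses
$$
	Q\eps P \circ \alpha QP \circ P\iota = Q\eps P \circ QP\iota \circ \alpha = \alpha
$$
and the same computation for $\beta$.

The first three sequences are split exact, which gives the vanishing.
In the last two the second arrow is an equivalence.
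So taking the first component identifies $[Xc, Xc']$ and $[Zc, Zc']$ with $[c, c']$.
As the first components of $X$ and $Z$ are the identity functor, both are fully faithful.

Finally consider $C(Yc, Yc')$.
From the first column and the middle row of \eqref{eq: table} we get
\begin{align*}
	d^0(\ph_1, \ph_2, \ph_3) &= \big(\inc_P \circ (\ph_1 - P\ph_2),\ \inc_1 \circ (\ph_2 - \ph_3)\big), \\
	d^1(\psi, \chi) &= \big(\psi_1 + \eps \circ P\chi_Q,\ \ \eps P \circ P(\alpha \circ \chi_P + \beta \circ \chi_Q),\ \ \psi_Q + Q\eps \circ \alpha Q \circ P\chi_Q\big).
\end{align*}
The middle entry of $d^1$ is the adjoint of $\theta^{-1} \circ (\chi_P, \chi_Q)$.
Therefore $d^1$ is bijective on the components $(\psi_1, \psi_Q, \chi_P, \chi_Q)$.
The map $d^0$ is surjective onto the other two components $(\psi_P, \chi_1)$, and its kernel consists of the triples $(P\ph, \ph, \ph)$.
Hence $Y$ is fully faithful.
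\end{proof}

\subsection{The remainder} \label{ss: remainder}
Let $\R \subset \T$ be the right orthogonal to the images of $Y$, $X$ and $Z$.

\begin{proof}[Proof of Theorem~\ref{t: adjunction}]
Proposition~\ref{p: semiorthogonal} gives the decomposition $\T = \langle \R, Y\C, X\C, Z\C \rangle$.

We prove (1).
If $P = 0$, then $Q = 0$ and
$$
	Yc = (0, c, c), \qquad Xc = (c, c, 0), \qquad Zc = (c, 0, 0).
$$
The fibre of $Xc \to (c, 0, 0)$ is $(0, c, 0)$, and the fibre of $Yc \to (0, c, 0)$ is $(0, 0, c)$.
So the three images generate $\T$, and $\R = 0$.

Conversely, assume $\R = 0$ and let $c \in \C$.
Consider the object $N = (0, c, c \oplus Pc)$ in which $g_1$ is the inclusion of $c$, $g_Q$ is the adjoint of the inclusion of $Pc$, and $g_P = 0$.
For this $N$ the second arrow of \eqref{eq: Z} is the identity.
So $N$ is right orthogonal to $Z\C$, and hence lies in $\langle Y\C, X\C \rangle$.
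Thus there is a cofibre sequence
$$
	N \to Ya \xrightarrow{\ \delta\ } Xb
$$
for some $a, b \in \C$.

Since $N_1 = 0$, the first component $\delta_1\colon Pa \to b$ is an equivalence.
On the other hand, $\delta$ commutes with the structure morphisms $f_1$.
That morphism is the identity for $Xb$ and zero for $Ya$, so
$$
	\delta_1 = f_1^{Xb} \circ \delta_1 = \delta_2 \circ f_1^{Ya} = 0.
$$
It follows that $b = 0$ and $Pa = 0$.
Then $N \simeq Ya$, and the second components give $c \simeq a$.
Hence $Pc = 0$ for every $c$, i.e.\ $P = 0$.

We prove (2).
The functors $P$ and $Q$ both have left adjoints, hence so does $U$.
By Lemma~\ref{l: gluing} the category $\Gl(U)$ is smooth and proper and its projections have left adjoints.
Consequently $\Psi$ has a left adjoint, and $\T$ is smooth and proper by the same lemma.
The inclusion of $\R$ has a left adjoint, so Lemma~\ref{l: smooth}\,(2) applies.
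\end{proof}

\begin{remark} \label{r: numerical}
Take $\C = \Perf k$ for a field $k$ and $P = k^2 \otimes -$.
Then $\T$ is the derived category of an algebra with three vertices.
The vector $(1, 1, 1)$ is fixed by the Serre operator and has square $-2$ for the Euler form.
The reflection in it takes the classes $(1, 0, 0)$, $(0, 0, 1)$, $(0, 1, 5)$ of a full exceptional collection to
$$
	(2, 1, 1), \qquad (1, 1, 2), \qquad (1, 2, 6).
$$
These are the classes of $Yk$, $Xk$ and $Zk$.
This is the analogy with \cite{Kr}.
\end{remark}

\section{Cofibres of natural transformations} \label{s: cones}
Let $\E$ be a stable $\infty$-category with a monoidal structure that is exact in each variable.
No braiding is assumed, since we need the case $\E = \Fun_\V(\C, \C)$.
Powers of objects are tensor powers.
We show in \S\ref{ss: squares} that a square has a weak centrality property, and in \S\ref{ss: annihilation} that squaring once more gives a morphism that annihilates its own cofibre.
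Split functors are obtained in \S\ref{ss: split}.

\subsection{Squares} \label{ss: squares}

\begin{lemma} \label{l: square}
Let $L \in \E$ be invertible, $\eta\colon L \to \one$ a morphism, and $y = \eta \otimes \eta$.
Then $L \otimes y = y \otimes L$ as morphisms $L^3 \to L$.
\end{lemma}
\begin{proof}
Since $L$ is invertible, there is $\eta'\colon L \to \one$ with $\eta' \otimes L = L \otimes \eta$.
For any $a\colon L \to \one$ the interchange law gives
$$
	a \otimes \eta = a \circ (L \otimes \eta) = a \circ (\eta' \otimes L) = \eta' \otimes a.
$$
Taking $a = \eta$ and then $a = \eta'$ we find $\eta \otimes \eta = \eta' \otimes \eta = \eta' \otimes \eta'$.
Therefore
$$
	L \otimes \eta \otimes \eta = \eta' \otimes \eta' \otimes L = \eta \otimes \eta \otimes L. \qedhere
$$
\end{proof}

\subsection{Annihilating the cofibre} \label{ss: annihilation}
The next lemma generalises the fact that $4$ annihilates the mod $4$ Moore spectrum, although $2$ does not annihilate the mod $2$ one.
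Analogous statements for elements of even degree in structured ring spectra are known, see Burklund~\cite{Bu}.

\begin{lemma} \label{l: annihilation}
Let $y\colon M \to \one$ be a morphism in $\E$ with $M \otimes y = y \otimes M$.
Put $x = y \otimes y$ and $P = \cof x$.
Then $x \otimes P\colon M^2 \otimes P \to P$ is null-homotopic.
\end{lemma}
\begin{proof}
Write $y_k = M^{k - 1} \otimes y\colon M^k \to M^{k - 1}$, so that $x = y_1 \circ y_2$.
Let $D\colon [4] \to \E$ be the chain $M^4 \to M^3 \to M^2 \to M \to \one$ of these morphisms.
We compare two diagrams $[2] \times [2] \to \E$,
$$
	G(i, j) = D(i + 2) \otimes D(j + 2), \qquad G'(i, j) = D(i + j).
$$
For either one, the outer square induces a morphism from the cofibre of the row $i = 0$ to the cofibre of the row $i = 2$.
For $G$ this morphism is $x \otimes P$.
For $G'$ it is zero, because it factors through the cofibre of the identity of $D(2)$.

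A diagram on $[2] \times [2]$ amounts to its twelve unit edges together with a homotopy in each of the four unit squares.
The homotopy in the outer square is the pasting of these four.
Each unit edge of $G$ has the form $M^a \otimes y \otimes M^b$.
By assumption it is homotopic to $y_{a + b + 1}$, which is the corresponding edge of $G'$.
After replacing $G$ by an equivalent diagram we may thus assume that $G$ and $G'$ have the same unit edges.

In the unit square with initial vertex $(i, j)$ the two homotopies then differ by a class
$$
	q_{ij}\colon \Sigma M^k \to M^{k - 2}, \qquad k = 4 - i - j.
$$
So the homotopies in the outer square differ by a class $\omega\colon \Sigma M^4 \to \one$ which is a signed sum of the four composites
$$
	\Sigma M^4 \to \Sigma M^k \xrightarrow{\ q_{ij}\ } M^{k - 2} \to \one,
$$
with the unlabelled arrows taken from $D$.
Consequently $x \otimes P$ is, up to sign, the composite
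$$
	M^2 \otimes P \to \Sigma M^4 \xrightarrow{\ \omega\ } \one \to P.
$$

For any $q\colon \Sigma M^k \to M^l$ the interchange law gives
$$
	q \circ \Sigma y_{k + 1} = q \otimes y = y_{l + 1} \circ (q \otimes M).
$$
Applying this $4 - k$ times shows that the summand of $\omega$ indexed by $(i, j)$ equals $x \circ (q_{ij} \otimes M^{4 - k})$.
Thus $\omega$ factors through $x$, and its composite with $\one \to P$ is zero.
\end{proof}

\subsection{Split functors} \label{ss: split}

\begin{prop} \label{p: split}
Let $L$ be an autoequivalence of a $\V$-linear category $\C$ and $\eta\colon L \to \id$ a natural transformation.
Let $x\colon L^4 \to \id$ be the horizontal composite of four copies of $\eta$, and put $P = \cof x$.
Then
\begin{enumerate}
	\item $P$ is split and has a left adjoint;
	\item $P = 0$ if and only if $\eta$ is an equivalence.
\end{enumerate}
\end{prop}
\begin{proof}
(1) Being a cofibre of a morphism between equivalences, $P$ has both adjoints.
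We have
$$
	\map(Pc, c') = \fib\big(\map(c, c') \to \map(L^4c, c')\big).
$$
By naturality the arrow sends $\ph$ to $x_{c'} \circ L^4\ph$.
So the right adjoint of $P$ is
$$
	Q = \fib(L^{-4}x\colon \id \to L^{-4}) \simeq \Sigma^{-1}L^{-4}P.
$$
By Lemma~\ref{l: square}, Lemma~\ref{l: annihilation} applies to $M = L^2$ and $y = \eta \otimes \eta$.
It shows that $xP\colon L^4P \to P$ is null-homotopic.
The cofibre of $xP$ is $PP$, hence $PP \simeq P \oplus \Sigma L^4P$ and
$$
	QP \simeq \Sigma^{-1}L^{-4}PP \simeq \Sigma^{-1}L^{-4}P \oplus P \simeq Q \oplus P.
$$

(2) We have $x = \eta \circ L\eta \circ L^2\eta \circ L^3\eta$.
If $x$ is invertible, then $\eta$ has a right inverse and $L^3\eta$ has a left inverse, so $\eta$ is invertible.
The converse is clear.
\end{proof}

\section{Categories with prescribed support} \label{s: Kronecker}
Fix a rigid category $\V$ and an object $V \in \V$.
In \S\ref{ss: Coxeter} we produce a natural transformation that degenerates exactly on the support of $V$.
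The main theorems are deduced in \S\ref{ss: proofs}.

\subsection{The Coxeter functor of a Kronecker category} \label{ss: Coxeter}
Let $\K(V) = \Gl(V \otimes -)$ be the category of triples $(a, b, f)$ with $a, b \in \V$ and $f\colon a \to V \otimes b$.
It has a full exceptional collection of length two, and it is smooth and proper by Lemma~\ref{l: gluing}.

We use the reflection functors of Bernstein--Gelfand--Ponomarev~\cite{BGP}, in the stable form studied by Dyckerhoff--Jasso--Walde~\cite{DJW}.
Passing to the cofibre identifies $\K(V)$ with the category of triples $(b, c, p\colon V \otimes b \to c)$.
Passing to the adjoint $p^\sharp\colon b \to V^\vee \otimes c$ identifies the latter with $\K(V^\vee)$.
This gives an equivalence $R_V\colon \K(V) \to \K(V^\vee)$.
Put
$$
	L = \Sigma^{-1} R_{V^\vee} R_V\colon \K(V) \to \K(V).
$$

\begin{lemma} \label{l: Coxeter}
There is a natural transformation $\eta\colon L \to \id$, compatible with base change, which is an equivalence if and only if $V = 0$.
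\end{lemma}
\begin{proof}
Keep the notation above, with $c = \cof f$.
Then
$$
	L(a, b, f) = (\fib f,\ \fib p^\sharp,\ f').
$$
Here $\fib f = \Sigma^{-1}c$, and $f'$ is adjoint to the first arrow in the fibre sequence
\begin{equation} \label{eq: fibre sequence}
	\Sigma^{-1}V^\vee \otimes c \to \fib p^\sharp \to b.
\end{equation}
We take the canonical morphisms $\fib f \to a$ and $\fib p^\sharp \to b$ as the components of $\eta$.

To obtain a morphism in $\K(V)$ we need a homotopy between the two composites from $\fib f$ to $V \otimes b$.
The composite through $a$ has a canonical null-homotopy.
So does the composite through $V \otimes \fib p^\sharp$, because it is adjoint to the composite in \eqref{eq: fibre sequence}.
Joining the two null-homotopies defines $\eta$.
Only fibre sequences and the duality for $V$ have been used, so the construction is natural, $\V$-linear, and compatible with base change.

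The cofibres of the two components of $\eta$ are $V \otimes b$ and $V^\vee \otimes c$.
They vanish for all $(a, b, f)$ if and only if $V = 0$.
\end{proof}

\subsection{Proofs of the main theorems} \label{ss: proofs}

\begin{proof}[Proof of Theorem~\ref{t: supports}]
(1) Apply Proposition~\ref{p: split} to $\C = \K(V)$ and the transformation of Lemma~\ref{l: Coxeter}.
Let $\T$ and $\R$ be the categories that \S\ref{s: adjunction} attaches to the resulting functor $P$.
They are smooth and proper by Theorem~\ref{t: adjunction}\,(2).
Each copy of $\K(V)$ contributes two exceptional objects, so the two decompositions of $\T$ give the two collections of length six.

Let $F\colon \V \to \V'$ be a symmetric monoidal functor of rigid categories.
Base change takes $(\K(V), L, \eta)$ to the corresponding triple for $FV$.
It takes $\theta$ and the null-homotopies chosen in \S\ref{ss: functors} to admissible choices over $\V'$.
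By \S\ref{s: linear}, the category $\R \otimes_\V \V'$ is therefore the remainder constructed from $FV$ with these choices.
Theorem~\ref{t: adjunction}\,(1), Proposition~\ref{p: split}\,(2) and Lemma~\ref{l: Coxeter} show that it is zero if and only if $FV = 0$.

By \eqref{eq: vanishing}, the kernel of $F$ contains $I(\R)$ if and only if it contains $V$.
Every thick tensor ideal is such a kernel, hence $I(\R) = \langle V \rangle$.

(2) The full collection is a basis of $K_0(\T)$ over the commutative ring $K_0(\V)$.
Let $S$ be the $6 \times 6$ matrix expressing the classes of the second collection in this basis.
By the second semiorthogonal decomposition $S$ has a left inverse, so it is invertible.

Now let $H$ be an additive invariant, i.e.\ a functor to an additive category that takes semiorthogonal decompositions to direct sums.
The ring $K_0(\V)$ acts on $H(\V)$, and the inclusion
$$
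	H(\V)^{6} \to H(\R) \oplus H(\V)^{6} \simeq H(\T) \simeq H(\V)^{6}
$$
is given by $S$.
It is an isomorphism, hence $H(\R) = 0$.

(3) By (1) and Lemma~\ref{l: smooth}\,(1), the ideals $I(\D)$ with $\D$ smooth and proper are exactly the ideals $\langle V \rangle$.
The supports of objects of $\V$ are exactly the closed subsets of $\Spc \V$ with quasi-compact complement, by Balmer~\cite[Proposition 2.14]{Ba}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t: sphere}]
Let $\R$ be given by Theorem~\ref{t: supports}\,(1) for $\V = \Sp$, and let $G \in \R$ be as in Lemma~\ref{l: smooth}\,(1).
The sphere generates $\Sp$.
So thick subcategories of $\Sp$ are tensor ideals, and $G$ generates $\R$ as a thick subcategory.
Thus $\R \simeq \Perf A$ for $A = \End G$.
Properness and smoothness of $\R$ say that $A$ is finite and is perfect as a bimodule.
Moreover $\langle A \rangle = I(\R) = \langle V \rangle$.

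For the last assertion take for $V$ a finite $p$-power torsion spectrum of type $n$, which exists by \cite{Mi}.
Being $p$-power torsion and being $K(m)$-acyclic are thick conditions.
So $A$ is $p$-power torsion, and $K(m)_*A = 0$ if and only if $K(m)_*V = 0$.
\end{proof}

\end{document}
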